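\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\OK}{\mathcal{O}_K}
\newcommand{\SW}{\mathbb{S}_W}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\KK}{\mathrm{K}}
\newcommand{\thh}{\mathrm{THH}}
\newcommand{\tp}{\mathrm{TP}}
\newcommand{\tc}{\mathrm{TC}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\lc}{\mathrm{lc}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\title{Topological Cyclic Homology of Finite Chain Rings}
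\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Liu and Wang computed the mod $p$ descent spectral sequence for the topological cyclic homology of the ring of integers of a $p$-adic field. We compute it for all finite quotients of that ring, in all degrees and with no condition on $p$ or on the ramification. We also determine its last column integrally. This gives a closed formula for the even $K$-groups of these quotients, the orders of all their $K$-groups, and a combinatorial formula for the number of generators of the $p$-parts of the odd ones.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $K$ be a finite extension of $\Q_p$ with uniformizer $\varpi$, residue field $k$, ramification index $e$ and inertia degree $f$. Put $d=[K(\zeta_p):K]$. Liu and Wang \cite{LW} construct a descent spectral sequence converging to $\tc_*(\OK)$, and their main theorem describes its $E^2$-term with $\Fp$-coefficients. It is a free $\Fp[\beta]$-module, where $\beta\in E^2_{0,2d}$. It lies in the columns $0,-1,-2$, and the last column is generated by a class $\lambda\gamma\in E^2_{-2,2d+2}$.

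In this paper we extend that computation to the finite chain rings
\[
R=\OK/\varpi^n,\qquad n\geq1 .
\]
Write $H^s(i)=E^2_{-s,2i}(\tc(R))$ and $\bar H^s(i)=E^2_{-s,2i}(\tc(R);\Fp)$. These are the syntomic cohomology groups of $R$ in weight $i$ \cite{AKN}.

Our first result is integral. For $i\geq1$ let $p^{\tau_i}$ be the order of $H^0(K,\Q_p/\Z_p(i))$, and put
\[
\Delta_i=\frac ne-s-\frac{i}{(p-1)p^s}\quad\text{with } s=\fl{\log_p i},\qquad
t_i=\max\bigl(0,\min(\tau_i,\fl{\Delta_i})\bigr).
\]
Put also $t_0=0$.

\begin{thm}\label{T:even}
For $i\geq1$ the map $\KK_{2i}(\OK;\Z_p)\to\KK_{2i}(R;\Z_p)$ is surjective, and
\[
\KK_{2i}(R)\cong H^2(i+1)\cong\Z/p^{t_i}.
\]
Consequently $\KK_{2i-1}(R)$ has order $(p^{fi}-1)\,p^{fi(n-1)+t_{i-1}}$.
\end{thm}

For example, if $p$ is odd and $c\geq1$, then $\KK_{2(p-1)c}(\Z/p^n)$ is cyclic of order $p^t$, where $t$ is the smaller of $1+v_p(c)$ and $\max(0,n-1-\lceil\log_pc\rceil)$.

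The other two columns are governed by the piecewise linear functions
\[
G_i(y)=ny-e\sum_{l\in\Z}p^{-l}\min(\fl{p^ly},i),\qquad y\geq0 .
\]
They are right continuous, jump only downwards, and satisfy $G_i(py)=pG_i(y)$. Write $v=v_p$, and put $\eta_l=ep^{l+1}/(p-1)$ and $\eta_\infty=\infty$.

\begin{defn}\label{D:adm}
Fix $i\geq1$. Let $y_0>0$ and $\omega=G_i(y_0)\in\Q$. The \emph{excursion} from $y_0$ is the largest interval $(y_0,y_1)$ on which $G_i>\omega$, and $\omega$ is its \emph{level}.
\begin{itemize}
\item It is \emph{low} if $y_1<\infty$ and $G_{i-1}\leq\omega+\eta_{v(\omega)}$ on it.
\item It is \emph{linked} if $G_{i-1}$ jumps at $y_1$, and $l=v(\omega-ny_1)$ satisfies $l\leq v(y_1)$ and $G_{i-1}(y_1^-)=\omega+\eta_l$.
\end{itemize}
Now let $y_0\in[i/p,i)\cap\frac1n\Z$. Let $J_0$ be the excursion from $y_0$, and $J_{a+1}$ the excursion from the right end of $J_a$.
\begin{itemize}
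\item If $p\mid n$, then $y_0$ is \emph{admissible} if $J_0$ is low and not linked.
\item If $p\nmid n$, then $y_0$ is \emph{admissible} if $y_0\notin\Z$ and, for some $a\geq0$, the excursions $J_0,\dots,J_a$ are low and $J_a$ is the first that is not linked.
\end{itemize}
Let $a_i$ be the number of admissible points.
\end{defn}

The number $a_i$ depends only on $p,e,n,i$, and it is found by a finite inspection; see \S\ref{S:comp} for an example. Put $\delta_i=1$ if $d\mid i$ and either $\Delta_i>1$, or $\Delta_i=1$ and $p\nmid n$. Otherwise put $\delta_i=0$.

\begin{thm}\label{T:main}
The descent spectral sequence converging to $\tc_*(R;\Fp)$ lies in the columns $0,-1,-2$ and collapses at the $E^2$-term.
\begin{enumerate}
\item[(1)] For $i\geq1$,
\[
\dim_{\Fp}\bar H^0(i)=fa_i+\delta_i,\qquad \dim_{\Fp}\bar H^2(i)=\min(t_{i-1},1),
\]
and $\dim_{\Fp}\bar H^1(i)$ is the sum of these two numbers. For $i\leq0$ the only non-zero groups are $\bar H^0(0)\cong\bar H^1(0)\cong\Fp$.
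\item[(2)] As an $\Fp[\beta]$-module, the $E^2$-term is the cohomology of the explicit complex of Proposition \ref{P:normal}. Its last column is $\Fp[\beta]/(\beta^N)\{\lambda\gamma\}$, where $N$ is the number of $c\geq1$ with $\Delta_{cd}\geq1$.
\item[(3)] Let $J=\lceil n/e\rceil$ and $c\geq1$. Then $\beta^c\neq0$ in the $E^2$-term if and only if
\[
\frac{cd}{p-1}<\frac{p^J-1}{p-1}-p^{J-1}\Bigl(J-\frac ne\Bigr).
\]
\end{enumerate}
In particular, the $p$-part of $\KK_{2i-1}(R)$ is a sum of exactly $fa_i+\delta_i$ non-trivial cyclic groups.
\end{thm}

\begin{rem}
The orders and the numbers of generators above depend only on $p,e,f,n$ and the image of the cyclotomic character. One would like the same to hold for the odd groups themselves, but this is false. The fields $\Q_2(\sqrt3)$ and $\Q_2(\sqrt6)$ both have $e=2$, $f=1$ and surjective $2$-adic cyclotomic character. The square of a unit of $\Z[\sqrt3]/8$ has the form $a+4b\sqrt3$ with $a$ odd, so $\KK_1$ of this ring has exponent $4$. But $(1+\sqrt6)^4=73+28\sqrt6\neq1$ in $\Z[\sqrt6]/8$.

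We do not determine the individual cyclic factors of the odd groups. Nor do we decompose the first two columns into cyclic $\Fp[\beta]$-modules, or solve the extension problems in $\tc_*(R;\mathbb F_2)$.
\end{rem}

The method is to write the descent complex in the coordinate $q=z_1/z_0$. In this coordinate the coaction multiplies each monomial by an explicit element. Integrally, this lets us compare the last column with a residue map on Laurent series. Modulo $p$, it lets us remove all higher terms from the differentials by a change of basis, and what remains is combinatorics.

\subsection*{Relation with other works}

For $i=1$, Theorem \ref{T:even} is due to Dennis and Stein \cite{DS}. For $n\leq e$ the ring $R$ is $k[z]/z^n$, whose $K$-groups were computed by Hesselholt and Madsen \cite{HM1}.

Antieau, Krause and Nikolaus \cite{AKN} give an algorithm for each individual group $\KK_j(R)$. They prove that the even groups vanish in large degrees, with a bound that is not sharp. They also bound the nilpotence order of $v_1$, a power of $\beta$ up to a unit, and show that this bound is sharp when $e\mid n$.

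For $R=\Z/p^n$, Hahn, Levy and Senger \cite{HLS} compute syntomic cohomology modulo $(p,v_1^{p^{n-2}})$ and prove the surjectivity in Theorem \ref{T:even}. Building on this, Krause and Senger \cite{KS} decide which groups $\KK_{2i}(\Z/p^n)$ are non-zero. To our knowledge, the orders of the even groups and the ranks of the odd groups were not known in all degrees, even for the rings $\Z/p^n$.

Our framework is that of \cite{LW}. The description of $\tp_0$ in \S\ref{S:tp} and the replacement of the cobar complex by an operator $\nabla$ are variants of constructions in \cite{AKN}. We include proofs because we need exact formulas. Moving classes back and forth with $\can$ and $\varphi$, as in Lemma \ref{L:Y}, is also the mechanism of the vanishing proof in \cite{KS}. The coordinate $q$ is familiar from logarithmic prismatic cohomology \cite{DL}, and the residue map is modelled on Herr's approach to local duality \cite{Herr}.

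\subsection*{Notation and conventions}

Put $W=W(k)$, $K_0=W[1/p]$ and $\fS=W[[z]]$, with $\varphi(z)=z^p$. Let $E=E(z)$ be the minimal polynomial of $\varpi$ over $K_0$, scaled so that $E(0)=p$. Let $\mu$ be its leading coefficient, with residue $\bar\mu$. By \cite[\S8]{LW}, we have $d\mid i$ if and only if $p-1\mid ei$ and $\bar\mu^i$ is a $(p-1)$-th power in $k$.

Write $x_+=\max(x,0)$. For $0\neq\omega\in\Z_p$ put $\epsilon(\omega)=p+\dots+p^{v(\omega)}$, which is $0$ for a unit. For an integer $m=\sum m_jp^j$ written in base $p$, put
\[
\nu(m)=\sum_{l=1}^m\epsilon(l)=\sum_jjm_jp^j,\qquad
c_m=\prod_{j=1}^{v(m)}\varphi^j(E),\qquad
C_m=c_1\cdots c_m=\prod_{j\geq1}\varphi^j(E)^{\fl{m/p^j}}.
\]
All forms of $\thh$ are $p$-completed, and $\SW$ denotes the spherical Witt vectors of $k$. Nygaard filtrations $\N^j$ are indexed by half the degree. The \emph{order} of a power series is its $z$-adic valuation.

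We use the following known facts about $K$-theory.
\begin{itemize}
\item For $j\geq1$ the group $\KK_j(R)$ is finite, its $p$-part is $\tc_j(R)$, and its prime-to-$p$ part is $\KK_j(k)$ \cite[\S2.1]{AKN}.
\item For $i\geq2$ we have $|\tc_{2i-1}(R)|=p^{fi(n-1)}|\tc_{2i-2}(R)|$. This is \cite[Proposition 1.5]{AKN}, due to Angeltveit for $e=1$.
\item For $j\geq1$ we have $\KK_j(\OK;\Z_p)=\tc_j(\OK)$. For $i\geq1$, both $\tc_{2i}(\OK)$ and the torsion subgroup of $\tc_{2i-1}(\OK)$ are cyclic of order $p^{\tau_i}$; see \cite{HM2} and \cite[Theorem VI.7.4]{Wei}.
\end{itemize}

\section{Structure of $\tp_0(R/\SW[z])$}\label{S:tp}

By \cite[\S11]{BMS} and \cite[\S2]{LW}, we have $\thh_*(\OK/\SW[z])=\OK[u]$ and $\tp_*(\OK/\SW[z])=\fS[\sigma^{\pm1}]$. Here $z\mapsto\varpi$, $\N^j\fS=E^j\fS$, $u=E\sigma$ and $\varphi(u)=\sigma$. We also work over $\SW[z,x_1,\dots,x_s]$, with $\varphi(x_a)=x_a^p$. The cyclotomic structure is natural for maps of bases that send each variable to a monomial or to $0$.

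Suppose that $\thh_*$ of an $\OK$-algebra over such a base is even, and let $A$ be the corresponding $\tp_0$. Then $A$ is Nygaard complete with $\mathrm{gr}\,A=\thh_{2*}$, and $\tc^-_{2j}=\N^jA\cdot\sigma^j\subset A\sigma^j=\tp_{2j}$. The Frobenius is $x\sigma^j\mapsto\varphi_j(x)\sigma^j$, where $\varphi_j=\varphi(E)^{-j}\varphi$.

\begin{lem}\label{L:basis}
Let $x_0\in\{0,1,z\}$. Regard $\OK$ as an $\SW[z,x]$-algebra through $x\mapsto x_0$, and put $A=\tp_0(\OK/\SW[z,x])$. Then $\thh_*(\OK/\SW[z,x])$ is the divided power algebra $\OK[u]\langle t_x\rangle$ on the class $t_x$ of $x-x_0\in\N^1A$. Hence, if $b_m\in\N^mA$ lifts $t_x^{[m]}$, then
\[
\N^jA=\prod_{m\geq0}E^{(j-m)_+}\fS\,b_m .
\]
\end{lem}
\begin{proof}
Multiplicativity of $\thh$ gives non-equivariant equivalences
\begin{align*}
\thh(\OK/\SW[z,x])&\simeq\thh(\OK/\SW[z])\otimes_{\SW[z]}\thh(\SW[z]/\SW[z,x])\\
&\simeq\thh(\OK/\SW[z])\otimes_{\OK}\mathrm{HH}(\OK/\OK[x]).
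\end{align*}
The homotopy of the last factor is a divided power algebra on a class of degree $2$, which generates the kernel of the augmentation in that degree. By \cite[\S3 and Appendix A]{LW}, $\N^1A/\N^2A=\mathrm{HH}_2(\OK/W[z,x])$ is free on $E$ and $x-x_0$. So $x-x_0$ generates the same kernel.
\end{proof}

\begin{prop}\label{P:D}
The ring $\thh_*(R/\SW[z])$ is even. The ring $D=\tp_0(R/\SW[z])$ embeds in $K_0[[z]]$ compatibly with $\varphi$. With $\gamma_m=z^{nm}/C_m$, we have
\[
\N^jD=\prod_{m\geq0}\ \prod_{0\leq a<n}W\cdot z^aE^{(j-m)_+}\gamma_m,\qquad
\varphi_j(E^{(j-m)_+}\gamma_m)=\varphi(E)^{(m-j)_+}\gamma_{pm}.
\]
\end{prop}
\begin{proof}
Take $x_0=0$ in Lemma \ref{L:basis}. We construct $b_m\in\N^mA$ with $C_mb_m=x^m$ by induction. Put $b_0=1$ and $b_{pm+a}=x^a\varphi_m(b_m)$ for $0\leq a<p$. The equation holds because $C_{pm+a}=\varphi(E)^m\varphi(C_m)$.

For $j\geq1$ the image of $\varphi^j(E)$ in $\OK$ lies in $p(1+\varpi\OK)$. So the image of $C_m$ is $m!$ times a unit. Since $\mathrm{gr}\,A$ is torsion free, the equation $C_mb_m=x^m$ forces $b_m$ to lie in $\N^mA$ and to lift a unit multiple of $t_x^{[m]}$. This completes the induction.

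Now $\thh(R/\SW[z])$ is the base change of $\thh(\OK/\SW[z,x])$ along $x\mapsto z^n$, that is, the cofiber of $x-z^n$. This element acts on homotopy groups as $-\varpi^n$, hence injectively. So the cofiber is even and $\N^jD=\N^jA/(x-z^n)\N^jA$. The relations $z^nb_{m-1}=c_mb_m$ show that the displayed elements span this quotient topologically. Under $b_m\mapsto\gamma_m$ they have distinct orders $nm+a$, so they form a topological basis and the map is injective.
\end{proof}

For $M\geq0$ put $\N^jD_M=\sum_{m\leq M}E^{(j-m)_+}\fS\gamma_m$, and let $D_M=\N^0D_M$ and $D_\infty=D$. Then $D_0=\fS$ and $D_M=D_{p\fl{M/p}}$. The module $\N^jD_M$ has a topological $W$-basis with one vector of each order $r\geq0$. Up to a unit, the leading coefficient of that vector is
\begin{equation}\label{E:lead}
p^{(j-m)_+}/m!,\qquad m=\min(\fl{r/n},M).
\end{equation}

\section{Hopf algebroids}

We use two cosimplicial bases. The first is $\SW[z_0,\dots,z_s]$ with $z_a\mapsto\varpi$, as in \cite{LW}. The second is $\SW[z,q_1,\dots,q_s]$ with $z\mapsto\varpi$ and $q_a\mapsto1$. Its cosimplicial structure is the one for which $z_a\mapsto zq_1\cdots q_a$ is a cosimplicial map $\iota$. Put
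\[
\Gamma'=\tp_0(\OK/\SW[z_0,z_1]),\qquad\Gamma=\tp_0(\OK/\SW[z,q]).
\]
Both are $\fS$-modules through $z=z_0$. Let $I'$ and $I$ be the kernels of their augmentations $\varepsilon$ to $\fS$. We write $\psi$ for every map induced by $z\mapsto z_1=qz$.

Choose lifts $b_m\in\Gamma$ as in Lemma \ref{L:basis}, with $b_0=1$, $b_1=q-1$ and $b_m\in I$ for $m\geq1$. Let $\theta:\Gamma\to\fS$ be the coefficient of $b_1$. Then $\theta(\N^j\Gamma)\subset\N^{j-1}\fS$.

\begin{lem}\label{L:theta}
The following hold.
\begin{enumerate}
\item[(1)] We have $\varphi^l(I)\subset c_{p^l}I$.
\item[(2)] For $w\geq1$ we have $\theta(q^w)=c_w\vartheta_w$, where $\vartheta_w\equiv w/p^{v(w)}\bmod(p,z)$.
\item[(3)] For $j\geq1$ we have $\psi(\varphi^j(E))=\rho_j\varphi^j(E)$, where $\rho_j\in1+zI$ and $\rho_j\equiv q^{ep^j}\bmod p$. Moreover $\psi(\sigma)=\rho\sigma$ with $\rho=\prod_{j\geq1}\rho_j$.
\item[(4)] We have $\iota(I')\subset z\Gamma$.
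\end{enumerate}
\end{lem}
\begin{proof}
(1) Since $I\subset\N^1\Gamma$, we have $\varphi(I)\subset\varphi(E)I$. Iterate.

(2) By (1), $q^w-1=\varphi^l(q^{w/p^l}-1)\in c_wI$, where $l=v(w)$. Also $q^w-1\equiv w(q-1)$ modulo $\N^2$, so $\theta(q^w)\equiv w\bmod E$. Now use $c_w(\varpi)\in p^l(1+\varpi\OK)$.

(3) Apply $\varphi^j$ to $E(qz)-E(z)\in zI$ and use (1). This gives $\rho_j$. The congruence follows from $E\equiv\mu z^e\bmod p$, since $\Gamma/p$ has no $z$-torsion. Next, $\rho=\psi(\sigma)/\sigma$ lies in $1+I$. Applying $\psi$ to $\varphi(E\sigma)=\sigma$ gives $\rho=\rho_1\varphi(\rho)$. Hence $\rho=\rho_1\cdots\rho_l\varphi^l(\rho)$, and $\varphi^l(\rho)\to1$ by (1).

(4) We have $\Gamma/z=\tp_0(k/\SW[q])$. The map $\Gamma'\to\Gamma/z$ is induced by a map of bases that kills $z_0$ and $z_1$. So it factors through $\varepsilon$.
\end{proof}

By (4) we can define $\theta'=z^{-1}\theta\iota:\Gamma'\to\fS$. Since $\iota(z_1-z_0)=z(q-1)$, both $\theta$ and $\theta'$ have the following properties. They are $\fS$-linear, kill $1$, and lower the Nygaard filtration by at most one. On associated graded modules they send $t_x$ to $1$ and kill the other $t_x^{[m]}$.

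Fix $i\in\Z$ and one of the two bases. Let $M^\bullet$ be $\tp_{2i}$ of $R$ over this base, and put $\N^jM^s=\N^j\tp_0\cdot\sigma^i$. We identify $M^0$ with $D$. Multiplicativity of $\thh$ and Lemma \ref{L:basis} show that all the $\thh_*$ involved are even. They also show that $M^{s+1}$ is the completed filtered tensor product of $M^s$ with $\Gamma$ (respectively $\Gamma'$) over the vertex $s$.

\begin{prop}\label{P:taylor}
For the second base, put $\nabla=(1\otimes\theta)\psi:M^0\to M^0$. There are $\xi_0=1$ and $\xi_m\in I\cap\N^m\Gamma$ for $m\geq1$, lifting $t_x^{[m]}$, such that
\[
\psi(x)=\sum_{m\geq0}\nabla^m(x)\,\xi_m .
\]
The complex $\N^jM^\bullet$ has no cohomology above degree $1$. The map $1\otimes\theta$ identifies its $1$-cocycles with $\N^{j-1}M^0$, with inverse $y\mapsto\sum_{m\geq1}\nabla^{m-1}(y)\xi_m$. The same holds for the first base, with $\theta'$ in place of $\theta$.
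\end{prop}
\begin{proof}
Let $\partial:\Gamma\to\Gamma$ be the coproduct followed by $1\otimes\theta$. The class $t_x$ is primitive, so on the associated graded $\partial$ sends $t_x^{[m]}$ to $t_x^{[m-1]}$. Hence $\partial:I\cap\N^j\to\N^{j-1}$ is bijective for $j\geq1$. Define $\xi_m\in I$ by $\partial\xi_m=\xi_{m-1}$. As $\varepsilon\partial=\theta$, we have $\theta(\xi_1)=1$ and $\theta(\xi_m)=0$ for $m\neq1$. The cosimplicial identities give $(1\otimes\partial)\psi=\psi\nabla$. Comparing coefficients yields the formula for $\psi$.

The map $1\otimes\partial$ on $M^{s+1}$ commutes with the cosimplicial operators on the vertices $0,\dots,s$. So we have an exact sequence of cosimplicial groups
\[
0\to\N^jM^\bullet\to\N^jM^{\bullet+1}\xrightarrow{1\otimes\partial}\N^{j-1}M^{\bullet+1}\to0 .
\]
The last two terms are resolutions of $\N^jM^0$ and $\N^{j-1}M^0$. This gives the vanishing above degree $1$.

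Let $c$ be a $1$-cocycle and $y=(1\otimes\theta)c$. Then $\varepsilon c=0$. Applying $1\otimes\theta$ to $d^1c=d^0c+d^2c$ gives $(1\otimes\partial)c=\psi(y)$. So $c$ is given by the stated formula.

Conversely, let $c$ be given by that formula. Then $(1\otimes\partial)c=\psi(y)$, so $1\otimes\partial$ kills $d^0c-d^1c$. Thus $d^0c-d^1c=d^2c'$ for some $c'$. The codegeneracy that merges the last two vertices gives $c'=-c$. Only the listed properties of $\theta$ were used, so the proof applies to $\theta'$.
\end{proof}

\section{The descent spectral sequence}

The construction of the descent spectral sequence in \cite[\S5]{LW} applies to $R$. Convergence uses only the connectivity of the fiber of $\thh(R/\SW)\to\thh(R/\SW[z])$, which is inherited from $\OK$ by base change. For the first base, the row of $E^1(\tc(R))$ in degree $2i$ is the total complex of $\can-\varphi:\N^iM^\bullet\to M^\bullet$. The odd rows vanish, and all terms are $p$-torsion free.

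From now on $\nabla$ and $\xi_m$ refer to the second base. The operator $\nabla$ depends on the weight $i$. By Proposition \ref{P:taylor}, the Frobenius acts on $1$-cocycles through
\begin{equation}\label{E:phinabla}
\varphi_i^\nabla(y)=\sum_{m\geq1}\alpha_m\,\varphi_{i-m}(\nabla^{m-1}y),\qquad\alpha_m=\theta(\varphi_m(\xi_m))\in\fS .
\end{equation}
Since $\xi_1\equiv q-1\bmod\N^2$, we have $\alpha_1\equiv\vartheta_p\equiv1\bmod(p,z)$.

The map $\iota$ commutes with $\varphi$, and $\theta\iota=z\theta'$. Therefore the row in degree $2i$ is quasi-isomorphic to
\begin{equation}\label{E:X}
X_i:\qquad\N^iD\xrightarrow{(\nabla,\,1-\varphi_i)}z\N^{i-1}D\oplus D\xrightarrow{(1-\varphi_i^\nabla)-\nabla}zD .
\end{equation}
Thus $H^s(i)=H^s(X_i)$ and $\bar H^s(i)=H^s(X_i/p)$. Both spectral sequences lie in three columns, and they collapse because the odd rows vanish. Let $X_i^{\log}$ be the larger complex obtained by omitting the two factors $z$. All of this holds for $\OK$ as well, with $\fS$ in place of $D$.

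By Lemma \ref{L:theta}(3), for $a,c\geq0$ we have
\begin{equation}\label{E:nabla}
\nabla(z^aE^c\gamma_m)=z^a\gamma_m\cdot\theta\Bigl(q^{a+nm}E(qz)^c\rho^i\prod_{j\geq1}\rho_j^{-\fl{m/p^j}}\Bigr).
\end{equation}
The last factor satisfies
\begin{equation}\label{E:modz}
\theta(\cdots)\in E^c\,\theta(q^{a+nm})+zE^{(c-1)_+}\fS .
\end{equation}

\begin{lem}\label{L:order}
Let $0\leq M\leq\infty$, and let $x=cz^r+\cdots$ have order $r$.
\begin{enumerate}
\item[(1)] We have $\nabla(\N^jD_M)\subset z\N^{j-1}D_M$. For $x\in D$ we have $\nabla x=urcz^r+\cdots$ with $u\in W^\times$.
\item[(2)] We have $\varphi_i^\nabla(z\N^{i-1}D_M)\subset zD_{pM}$. For $x\in\N^{i-1}D$ we have $\varphi_i^\nabla x=u'p^{1-i}\varphi(c)z^{pr}+\cdots$ with $u'\in W^\times$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) follows from \eqref{E:nabla}, \eqref{E:modz} and Lemma \ref{L:theta}(2). When $a=0$ and $m\geq1$, use $\theta(q^{nm})\in c_m\fS$ and $c_m\gamma_m=z^n\gamma_{m-1}$.

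Part (2) follows from (1), \eqref{E:phinabla} and Proposition \ref{P:D}. Indeed, the $m$-th term of \eqref{E:phinabla} contributes a multiple of $p^{m-i}\varphi(c)$ to the coefficient of $z^{pr}$, and $\alpha_1$ is a unit.
\end{proof}

The elements of $zD$ of order greater than $n(i-1)$ lie in $z\N^{i-1}D$. By the lemma, $1-\varphi_i^\nabla$ is bijective on them. In particular $H^2(1)=0$. For $i\leq0$ it follows that $X_i$ is quasi-isomorphic to $1-p^{-i}\varphi:W\to W$.

For $i\geq1$ we have $H^0(i)=0$. Indeed, $\nabla$ kills no element of positive order, and $1-\varphi_i$ kills no element of order $0$. Hence
\begin{equation}\label{E:tc}
\tc_{2i-1}(R)=H^1(i),\qquad\tc_{2i}(R)=H^2(i+1)\qquad(i\geq1),
\end{equation}
and likewise for $\OK$.

\section{The last column of the integral $E^2$-term}\label{S:even}

In this section $i\geq1$, and the weight is $i+1$ unless another is indicated. Put
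\[
Y_M=zD_{pM}\big/\bigl(\nabla D_{pM}+(1-\varphi^\nabla)z\N^iD_M\bigr).
\]
Then $Y_0=\tc_{2i}(\OK)\cong\Z/p^{\tau_i}$.

\begin{lem}\label{L:Y}
The map $Y_0\to Y_i$ is surjective. The group $H^2(i+1)$ is the quotient of $Y_i$ by the image of $\sum_{i\leq m\leq pi}z\fS\gamma_m$.
\end{lem}
\begin{proof}
We claim that for $M\leq i$,
\[
zD_{pM}=\nabla(zD_{pM})+\varphi^\nabla(z\N^iD_M).
\]
By completeness it suffices to hit the leading term of the basis vector of each order $r\geq1$. If $p\nmid r$, use Lemma \ref{L:order}(1). Let $r=pr'$ and $m=\min(\fl{(r'-1)/n},M)$. By \eqref{E:lead}, the leading coefficient to be hit is $1/(pm)!$ up to a unit. The basis vector of $z\N^iD_M$ of order $r'$ has leading coefficient $p^{i-m}/m!$. By Lemma \ref{L:order}(2) its image has leading coefficient $p^{-m}/m!$, which is $1/(pm)!$ up to a unit. This proves the claim.

So in $Y_i$ every element of $zD_{pM}$ is equivalent to an element of $zD_M=zD_{p\fl{M/p}}$. Iterating, we reach $zD_0$.

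For the second statement, the elements of $zD$ of order greater than $ni$ vanish in $H^2(i+1)$. Modulo these elements we have $zD=zD_{pi}$, $z\N^iD=z\N^iD_i$ and $\nabla D=\nabla D_{pi}$. The elements of $zD_{pi}$ of order greater than $ni$ form the stated sum.
\end{proof}

Fix $t\geq1$ and put $\cM=(\fS/p^t)[1/z]$. Every $\varphi^j(E)$ is invertible in $\cM$, and $q$ is invertible in $\Gamma$. So $\psi$ extends to $\cM$. In each weight $j$ we obtain operators $\nabla$, $\varphi_j$ and $\varphi_j^\nabla$ on $\cM$, given by the same formulas. The sum \eqref{E:phinabla} converges because $\nabla$ preserves each $z^{-a}\fS/p^t$. The expansion of $\psi$ in Proposition \ref{P:taylor} still holds, and it gives $\nabla\varphi_j=\varphi_j^\nabla\nabla$. Let $X_j(\cM)$ be the resulting complex $\cM\to\cM^2\to\cM$. The natural maps $D_M\to\cM$, for $M<\infty$, commute with all these operators.

For $t=1$, formula \eqref{E:phinabla} shows that
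\begin{equation}\label{E:val}
\varphi_j^\nabla(cz^w+\cdots)=\bar\mu^{-p(j-1)}c^pz^{p(w-e(j-1))}+\cdots\quad\text{in }k((z)).
\end{equation}

\begin{lem}\label{L:etale}
For $j\geq1$ the map $X_j^{\log}(\OK)/p^t\to X_j(\cM)$ is a quasi-isomorphism. For $j\geq2$ so is $X_j(\OK)\to X_j^{\log}(\OK)$.
\end{lem}
\begin{proof}
For the first map we may take $t=1$. Its cokernel is built from
\[
1-\varphi_j:k((z))/z^{ej}k[[z]]\to k((z))/k[[z]],\qquad
1-\varphi_j^\nabla:k((z))/z^{e(j-1)}k[[z]]\to k((z))/k[[z]].
\]
In both maps the Frobenius supplies the leading term. So both are injective, and the leading terms in their images are exactly those whose exponent is a negative multiple of $p$. If $p\nmid w$, then $\nabla(cz^w+\cdots)=wcz^w+\cdots$. Hence $\nabla$ induces a bijection between the two cokernels.

The cokernel of the second map is $1-\varphi_j^\nabla:E^{j-1}\fS/zE^{j-1}\fS\to\fS/z\fS$. It sends $p^{j-1}c$ to $p^{j-1}c-u'\varphi(c)$ with $u'$ a unit, so it is bijective for $j\geq2$.
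\end{proof}

Let $\cR_j=\sum_{a<t}p^az^{-aep^j}\fS\subset\cM$. These subrings increase with $j$, and $z^{(t-1)ep^j}\cR_j\subset\fS/p^t$. We have
\begin{equation}\label{E:Ej}
\varphi^j(E)=\varphi^j(\mu)z^{ep^j}\bigl(1+pV_jz^{-ep^j}\bigr),\qquad V_j\in\fS^\times .
\end{equation}
Hence $\gamma_m\in z^{nm-e\nu(m)}\cR_j^\times$ whenever $m<p^{j+1}$.

\begin{prop}\label{P:res}
Suppose $1\leq t\leq\tau_i$, and put $B=pei/(p-1)$. There are an element $b\in z^B\cR_0^\times$ and a homomorphism $\ell:\cM\to\Z/p^t$ with the following properties.
\begin{enumerate}
\item[(1)] The map $\ell$ induces an isomorphism $Y_i/p^t\cong\Z/p^t$.
\item[(2)] We have $\ell(zb\fS)=0$ and $\ell(Wb)=\Z/p^t$.
\end{enumerate}
\end{prop}
\begin{proof}
By Lemma \ref{L:etale}, $H^2(X_{i+1}(\cM))\cong Y_0/p^t\cong\Z/p^t$. Let $\ell$ be the projection to this group. The isomorphism factors through the surjection $Y_0/p^t\to Y_i/p^t$, which gives (1).

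By \eqref{E:tc}, $H^0(X_i(\OK)/p^t)=\tc_{2i-1}(\OK)[p^t]\cong\Z/p^t$. Let $b\in E^i\fS/p^t$ be a generator. Then $b\not\equiv0\bmod p$ and $\varphi(b)=\varphi(E)^ib$. By Proposition \ref{P:taylor}, $\psi(b\sigma^i)=b\sigma^i$. The equation for $\varphi(b)$ shows that $b\bmod p$ has order $B$, so $b$ is a unit of $\cM$.

Multiplication by $b$ is therefore an isomorphism $X_1(\cM)\to X_{i+1}(\cM)$. By Lemma \ref{L:etale}, $H^2(X_1(\cM))$ is generated by the image of $\fS$. The image of $z\fS$ is zero, since $1-\varphi_1^\nabla$ is bijective on $z\fS$. This gives (2).

It remains to show that $b'=z^{-B}b$ lies in $\cR_0^\times$. We have $\varphi(b')=Ub'$ with $U=\varphi(E/z^e)^i\in\cR_1^\times$. We show by induction on $a\geq1$ that $b'=b''+p^ax$ with $b''\in\cR_0^\times$ and $x\in\cM$. This is clear for $a=1$. If it holds for some $a<t$, then
\[
p^a(\varphi(x)-Ux)=Ub''-\varphi(b'')\in\cR_1 .
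\]
In an element of $\cR_1$, the coefficients of $z^r$ with $r<-aep$ are divisible by $p^{a+1}$. So $x^p-Ux$ has order at least $-aep$ modulo $p$. Hence $x$ has order at least $-ae$ modulo $p$, and $p^ax\in p^az^{-ae}\fS+p^{a+1}\cM$. This completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:even}]
Lemma \ref{L:Y} gives the surjectivity. So $H^2(i+1)$ is cyclic of order dividing $p^{\tau_i}$. Let $1\leq t\leq\tau_i$. By Lemma \ref{L:Y} and Proposition \ref{P:res}, $p^t$ divides this order if and only if
\begin{equation}\label{E:crit}
\ell(z\fS\gamma_m)=0\quad\text{for all }i\leq m\leq pi .
\end{equation}
We show that this is equivalent to $t\leq\Delta_i$. With $s=\fl{\log_pi}$, that inequality reads
\begin{equation}\label{E:ineq}
p^{s+1}(n-(s+t)e)\geq B .
\end{equation}

Assume \eqref{E:ineq}. Let $i\leq m\leq pi$ and $j=\fl{\log_pm}\in\{s,s+1\}$. Since $\nu(m)\leq jm$ and $p^j\leq m$,
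\[
nm-e\nu(m)-(t-1)ep^j\geq m\,(n-(j+t-1)e).
\]
If $j=s+1$, the right side is at least $B$ by \eqref{E:ineq}. If $j=s$, then \eqref{E:ineq} and $i\geq p^s$ give $n-(s+t-1)e\geq pe/(p-1)$, so the right side is again at least $B$. Thus $\gamma_m/b\in z^{(t-1)ep^j}\cR_j\subset\fS/p^t$, and \eqref{E:crit} holds.

Now assume that \eqref{E:ineq} fails. Take $j=s+1$ and $m=p^j$, so that $i\leq m\leq pi$. The integer $a=B-p^j(n-(s+t)e)$ is positive. By \eqref{E:Ej},
\[
z^a\gamma_m/b=z^{(t-1)ep^j}\,U'\,\bigl(1+pV_jz^{-ep^j}\bigr)^{-1},\qquad U'\in\cR_{j-1}^\times .
\]
Expand the right side in powers of $pz^{-ep^j}$ and $pz^{-ep^{j-1}}$. Every term lies in $z\fS$, except the one involving $(pz^{-ep^j})^{t-1}$, which lies in $p^{t-1}\fS^\times$. So $\ell(Wz^a\gamma_m)=p^{t-1}\Z/p^t\neq0$, and \eqref{E:crit} fails.

Hence $H^2(i+1)\cong\Z/p^{t_i}$. The remaining statements follow from \eqref{E:tc} and the facts recalled in the introduction.
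\end{proof}

\section{Algebraic Tate differentials modulo $p$}

Put $\bar N^j=\N^jD/p$, and for real $y\geq0$ put
\[
h_j(y)=ny-e\nu(\fl y)+e(j-\fl y)_+ .
\]
For integers $m\geq0$ and $w\geq h_j(m)$ define
\[
\langle m,w\rangle_j=\bar\mu^{\nu(m)-(j-m)_+}\,z^{w-h_j(m)}E^{(j-m)_+}\gamma_m\in\bar N^j .
\]
The scalar is chosen so that the same expression equals $z^w$ in $k((z))$. By Proposition \ref{P:D}, the symbols with $w<h_j(m)+n$ form a topological $k$-basis of $\bar N^j$, and
\begin{equation}\label{E:rel}
\langle m,w\rangle_j=\langle m+1,w\rangle_j\quad\text{for }w\geq h_j(m)+n .
\end{equation}
We identify $z\N^jD/p$ with $\bar N^j$ by dividing by $z$ before reducing, and we put $[m,w]_j=\langle m,w-1\rangle_j$. Thus $X_i/p$ has the form $\bar N^i\to\bar N^{i-1}\oplus\bar N^0\to\bar N^0$. The maps denoted by $1$ in \eqref{E:X} become maps $\can$, which change only the subscript of a symbol.

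For $0\neq\omega\in\Z_p$ put $\lc(\omega)=\bar\mu^{\epsilon(\omega)}\omega/p^{v(\omega)}\in k^\times$. In weight $i$, we attach to an integer $w$ the element
\[
\omega=w-\frac{pei}{p-1}\in L_i:=\Z-\frac{ei}{p-1}.
\]
Put $\Theta(\omega)=\omega+\eta_{v(\omega)}$. This map preserves $v$ and satisfies $\Theta(p\omega)=p\Theta(\omega)$. It is a bijection $L_i\setminus\{0\}\to L_{i-1}\setminus\{0\}$, and on the underlying integers it is $w\mapsto w+e\epsilon(\omega)$.

\begin{prop}\label{P:normal}
The complex $X_i/p$ is isomorphic to the complex with the same terms and the same maps $\can$, whose other maps are as follows. The Frobenius-semilinear maps are
\[
\varphi\langle m,w\rangle_i=\bar\mu^{-pi}\langle pm,p(w-ei)\rangle_0,\qquad
\varphi^\nabla[m,w]_{i-1}=\bar\mu^{-p(i-1)}[pm,p(w-e(i-1))]_0 .
\]
For $j\in\{0,i\}$ the $k$-linear map $\nabla$ is
\[
\nabla\langle m,w\rangle_j=\lc(\omega)\,[m,w+e\epsilon(\omega)]_{j-1},
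\]
read as $0$ if $\omega=0$, except that for $m\geq1$ and $w=h_j(m)$ one adds
\begin{equation}\label{E:extra}
n\,\lc(m)\bigl([m-1,w+e\epsilon(m)]_{j-1}-[m,w+e\epsilon(m)]_{j-1}\bigr).
\end{equation}
(If moreover $m\geq j$ and $p\nmid nm$, the two terms $[m,w]_{j-1}$ are undefined but cancel.)

Under these isomorphisms $\beta$ multiplies each symbol by a fixed $(p-1)$-th root of $\bar\mu^{pd}$ and raises $w$ by $ped/(p-1)$.
\end{prop}
\begin{proof}
The formula for $\varphi$ holds in $X_i/p$ by Proposition \ref{P:D}.

By Lemma \ref{L:theta}, $q^\omega$ is defined in $\Gamma/p$ for $\omega\in\Z_p$, and $\rho\equiv q^{-pe/(p-1)}$. Moreover $\theta(1)=0$, and for $\omega\neq0$,
\[
\theta(q^\omega)=\lc(\omega)\,z^{e\epsilon(\omega)}\,U_\omega,\qquad U_\omega\in1+zk[[z]].
\]
For the symbol $\langle m,w\rangle_j$, the last factor of \eqref{E:nabla} is $E^c\theta(q^\omega)$ modulo $p$. Hence in $X_i/p$ we have
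\begin{equation}\label{E:true}
\nabla\langle m,w\rangle_j=\lc(\omega)\,U_\omega\,[m,w+e\epsilon(\omega)]_{j-1}
\end{equation}
whenever $w>h_j(m)$ or $m=0$.

Suppose $m\geq1$ and $w=h_j(m)$, and let $c=(j-m)_+$. Write $\theta(q^{nm})=c_m\alpha$. Then $\alpha\equiv nm/p^{v(m)}\bmod(p,z)$. By \eqref{E:modz},
\[
z^{-1}\nabla(E^c\gamma_m)=\alpha\,z^{n-1}E^c\gamma_{m-1}+\alpha'E^{(c-1)_+}\gamma_m,\qquad\alpha'\in\fS .
\]
If $c\geq1$ or $p\mid m$, then $\kappa=z^{n-1}E^c\gamma_{m-1}-(E^cc_m/z)\gamma_m$ is defined in $\bar N^{j-1}$ and is killed by $z$. The right side is then $\alpha(0)\kappa+z^{-1}\theta(q^\omega)E^c\gamma_m$. After scaling, this is \eqref{E:true} plus \eqref{E:extra}.

If $c=0$ and $p\nmid m$, then $\gamma_m=z^n\gamma_{m-1}$, and \eqref{E:true} applies to $\langle m-1,w\rangle_j=\langle m,w\rangle_j$. As $\omega\equiv nm\bmod p$, this agrees with the statement up to the factor $U_\omega$.

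We now remove the factors $U_\omega$. Let $w\in\Z$ and $T=w-pe(i-1)/(p-1)$. If $T\neq0$, put $U^{(w)}=U_\omega$, where $\Theta(\omega)=T$. If $T=0$, then by \eqref{E:val} the additive map $\bar\mu^{p(i-1)}\varphi_i^\nabla$ preserves $z^w+z^{w+1}k[[z]]$ and is contracting on it. Let $U^{(w)}z^w$ be its fixed point. In $k((z))$ we then have
\begin{equation}\label{E:conj}
\varphi_i^\nabla\bigl(U^{(w)}z^w\bigr)=\bar\mu^{-p(i-1)}\,U^{(w')}z^{w'},\qquad w'=p(w-e(i-1)).
\end{equation}
For $T=0$ this is the definition. For $T\neq0$ it follows from $\varphi_i^\nabla\nabla=\nabla\varphi_i$, together with $\nabla z^a=\theta(q^{a-pei/(p-1)})z^a$ and $\lc(p\omega)=\bar\mu^p\lc(\omega)^p$.

Define automorphisms $A$ of $\bar N^{i-1}$ and $\bar N^0$ by $A[m,w]=U^{(w)}[m,w]$. They respect \eqref{E:rel}, commute with $\can$, and fix all elements killed by $z$. So $A^{-1}\nabla$ is the map in the statement.

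By \eqref{E:nabla} and \eqref{E:phinabla}, $\varphi_i^\nabla$ maps $zE^{(i-1-m)_+}\fS\gamma_m$ into $z\fS\gamma_{pm}$. Modulo $p$ both of these modules embed in $k((z))$. So \eqref{E:conj} shows that $A^{-1}\varphi_i^\nabla A$ is the map in the statement.

Finally, $\beta$ is represented by the stated multiple of $z^{ped/(p-1)}\sigma^d$, since this element is fixed by $\varphi$ and $\psi$. It acts on all terms by multiplication. It preserves $\omega$ and $T$ and commutes with $\varphi^\nabla$, so it commutes with $A$.
\end{proof}

\begin{rem}
The same proof applies to $\OK$, with only the symbols $m=0$ and no relations. The formula for $\nabla$ is then a closed form of the refined algebraic Tate differentials of \cite[\S6]{LW}.
\end{rem}

\section{The $E^2$-term of the mod $p$ descent spectral sequence}

Fix $i\geq1$. We compute $\bar H^0(i)$ from Proposition \ref{P:normal}.

The function $h_j$ tends to $-\infty$. Hence $\bar N^j$ is the product over $w$ of the finite-dimensional spans of the symbols $\langle m,w\rangle_j$. Send $\langle m,w\rangle_j$ to the characteristic function of $\{y>m\}$. This respects \eqref{E:rel}. It identifies the $w$-th factor with the locally constant $k$-valued functions on
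\[
\{y\geq0:h_j(y)>w\}
\]
that vanish at $0$, if $0$ belongs to this set. Indeed, the basis vectors correspond to the points where $h_j=w$, and these are the left ends of the components not containing $0$. In these terms $\can$ and multiplication by $z$ are restriction maps.

For $a\in\Z$ put
\[
H_{i,a}(y)=ny-e\sum_{l<a}p^{-l}\fl{p^ly}-e\sum_{l\geq a}p^{-l}i=p^{-a}H_{i,0}(p^ay).
\]
As a function of $a$, this increases while $p^ay<i$ and does not increase afterwards. Thus
\[
G_i=\sup_aH_{i,a},\qquad h_0-\frac{pei}{p-1}=H_{i,0},\qquad h_i-\frac{pei}{p-1}=\max(H_{i,0},H_{i,1}).
\]
On $[i/p,i]$ we have $G_i=H_{i,1}$. Let $\Lambda=\bigcup_ap^{-a}L_i$, and note that $L_i=\{\omega\in\Lambda:v(\omega)\geq0\}$. Inside $[0,\infty)\times\Lambda$ put
\[
\Omega^0=\{(y,\omega):\omega<H_{i,0}(y)\},\qquad\Omega=\{(y,\omega):\omega<G_i(y)\}=\bigcup_{a\in\Z}p^a\Omega^0 .
\]

\begin{lem}\label{L:chi}
The elements $x\in\bar N^i$ with $\can(x)=\varphi(x)$ and $z\nabla x=0$ correspond bijectively to the functions $\chi:\Omega\to k$ that are locally constant in $y$, satisfy
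\begin{equation}\label{E:equiv}
\chi(py,p\omega)=\bar\mu^{-pi}\chi(y,\omega)^p,
\end{equation}
and vanish wherever $y=0$ or $G_{i-1}(y)>\Theta(\omega)$.
\end{lem}
\begin{proof}
An element $x$ is a function $\chi$ on the part of $\Omega^0\cup p^{-1}\Omega^0$ where $v(\omega)\geq0$. The equation $\can(x)=\varphi(x)$ says two things. First, \eqref{E:equiv} holds when $(py,p\omega)\in\Omega^0$ and $v(\omega)\geq0$. Second, $\chi$ vanishes at the points of $\Omega^0$ with $v(\omega)=0$.

Extend $\chi$ by zero to the points of $\Omega^0$ with $v(\omega)<0$. For each point, the set of $a$ with $p^a(y,\omega)\in\Omega^0$ is an interval. So $\chi$ extends uniquely to a function on $\Omega$ satisfying \eqref{E:equiv}, and this extension is locally constant in $y$. Therefore the solutions of $\can(x)=\varphi(x)$ are the locally constant solutions of \eqref{E:equiv} that vanish for $y=0$ and on $\Omega^0\cap\{v(\omega)\leq0\}$.

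The term \eqref{E:extra} is killed by $z$, or else it only replaces $m$ by $m-1$ in a symbol. Also $\Theta$ is injective. So $z\nabla x=0$ if and only if $\chi(y,\omega)=0$ whenever $v(\omega)\geq0$ and $\max(H_{i-1,0},H_{i-1,1})(y)>\Theta(\omega)$.

Suppose $\chi$ satisfies these conditions and $G_{i-1}(y)>\Theta(\omega)$. By \eqref{E:equiv} we may assume $v(\omega)=0$. If $y<i$, then $G_{i-1}(y)=H_{i-1,a}(y)$ for some $a\geq0$, so $\chi$ vanishes at $p^a(y,\omega)$. If $y\geq i$, then $p^a(y,\omega)\in\Omega^0$ for some $a\leq0$, and again $\chi$ vanishes there.

Conversely, vanishing where $G_{i-1}>\Theta$ implies both conditions, because $G_{i-1}\geq H_{i-1,a}$ and $H_{i-1,0}=H_{i,0}+\eta_0$.
\end{proof}

Such a $\chi$ is supported on low excursions, except that it may be a non-zero constant on $(0,\infty)\times\{0\}$ when $G_i>0$ on $(0,\infty)$. We write $\chi(J)$ for its value on a component $J$.

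Up to scaling by powers of $p$, every excursion starts at a unique $y_0\in[i/p,i)$. For $y\geq ip^l$ we have $G_{i-1}(y)\geq G_i(y)+\eta_l$. So a low excursion from such a $y_0$ with level $\omega\in\Lambda$ has $v(\omega)\geq0$. This is equivalent to $ny_0\in\Z$. Thus the scaling classes of low excursions with level in $\Lambda$ correspond to the points $y_0\in[i/p,i)\cap\frac1n\Z$ whose excursion is low.

The jumps of $G_{i-1}$ are, up to scaling, the integers $m\in[i/p,i)$. For such an $m$ put
\[
r=v(m),\qquad\omega_1=G_i(m),\qquad T=G_{i-1}(m^-)=\omega_1+\eta_r .
\]
If $T\neq0$, put $\omega_2=\Theta^{-1}(T)$.

\begin{lem}\label{L:constraint}
Let $x$ and $\chi$ be as in Lemma \ref{L:chi}. Then $\nabla x=0$ if and only if, for every integer $m\in[i/p,i)$,
\begin{equation}\label{E:constraint}
n\,\lc(m)\bigl(\chi(m^+,\omega_1)-\chi(m^-,\omega_1)\bigr)+\lc(\omega_2)\,\chi(m^-,\omega_2)=0 .
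\end{equation}
The last term is omitted if $T=0$.
\end{lem}
\begin{proof}
The kernel of $z$ on $\bar N^j$ has a topological basis
\[
\kappa_m=[m-1,h_j(m^-)]_j-[m,h_j(m^-)]_j,
\]
where $m$ runs over the jumps of $h_j$. Here $\kappa_m$ is the characteristic function of $(m-1/n,m)$. For $j=i-1$, the map $\can$ kills $\kappa_m$ if $m<i$ and preserves it if $m\geq i$. The element $\varphi^\nabla\kappa_m$ is a multiple of $\kappa_{pm}$, and it is non-zero if $m<i$.

Now $\nabla x$ is a combination of the $\kappa_m$, and $\can(\nabla x)=\varphi^\nabla(\nabla x)$. If $\nabla x\neq0$, comparing lowest terms shows that the least $m$ that occurs lies in $[i/p,i)$.

For $m$ in this range, the coefficient of $\kappa_m$ is the value of $\nabla x$ at $y=m^-$ in the factor containing $\kappa_m$. The main terms of $\nabla$ contribute $\lc(\omega_2)\chi(m^-,\omega_2)$. The term \eqref{E:extra} contributes $n\,\lc(m)$ times the coefficient of $\langle m,h_i(m)\rangle_i$ in $x$. That coefficient is the jump of $\chi(\cdot,\omega_1)$ at $m$.
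\end{proof}

\begin{lem}\label{L:caseC}
If $v(\omega_1)>r$ and $T\neq0$, then $\chi(m^-,\omega_2)=0$.
\end{lem}
\begin{proof}
Here $v(\omega_2)=v(T)>r$, so $\omega_2<\omega_1$. Put $H=H_{i,1}$. Then $G_i\geq H$ and $G_{i-1}\geq H+e/(p-1)$. Also $\omega_1=H(m)$ and $T=H(m^-)+e/(p-1)$. So it suffices to join $m$, inside $\{H\geq\omega_1\}$, either to $0$ or to a point where $H>H(m^-)$.

If $y_j$ are the digits of $\fl y$ in base $p$, then
\begin{equation}\label{E:digits}
H(y)=n(y-\fl y)+\sum_jy_jp^j(n-e(j+1))-\frac{ei}{p-1}.
\end{equation}
Put $e_l=e(1+p+\dots+p^l)$. The function $H$ drops by $e_{v(m')}$ at each positive integer $m'$. For $p^r\mid m'$, formula \eqref{E:digits} gives
\begin{equation}\label{E:block}
H((m'+p^r)^-)=H(m')+e_r+p^r(n-e(r+1)).
\end{equation}

Suppose $n>e(r+1)$. Then $H\geq H(m)$ on $[m,m+p^r)$ by \eqref{E:digits}, and $H((m+p^r)^-)>H(m^-)$ by \eqref{E:block}.

Suppose $n\leq e(r+1)$. For $p^r\mid m'$ and $y\in[m',m'+p^r)$, formula \eqref{E:digits} gives
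\[
H((m'+p^r)^-)-H(y)\leq e(r+1)+\sum_{j<r}(p-1)p^je(r-j)=e_r .
\]
For $m'>0$, formula \eqref{E:block} gives $H(m'^-)\geq H((m'+p^r)^-)$, with strict inequality if $v(m')>r$. Move left from $m$ in steps of $p^r$ to the nearest multiple $m_0$ of $p^{r+1}$. Then $H\geq H(m^-)-e_r=\omega_1$ on $[m_0,m]$, and either $m_0=0$ or $H(m_0^-)>H(m^-)$.
\end{proof}

\begin{prop}\label{P:H0}
We have $\dim_{\Fp}\bar H^0(i)=fa_i+\delta_i$.
\end{prop}
\begin{proof}
We first simplify \eqref{E:constraint}.
\begin{itemize}
\item If $v(\omega_1)<r$, then $v(\omega_2)=v(\omega_1)$ and $\omega_2>\omega_1$. Also $\chi(m^-,\omega_1)=0$, since $T>\Theta(\omega_1)$.
\item If $v(\omega_1)=r$, then $\omega_2=\omega_1$.
\item If $v(\omega_1)>r$, the last term of \eqref{E:constraint} vanishes by Lemma \ref{L:caseC}.
\end{itemize}
Put $l=\min(r,v(\omega_1))$. Let $J_m^+$ be the excursion from $m$, and let $J_m^-$ be the component of level $T-\eta_l$ that ends at $m$. In all three cases the equation takes the form
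\begin{equation}\label{E:link}
n\,\lc(m)\,\chi(J_m^+)+s_m\,\chi(J_m^-)=0 .
\end{equation}
Here $s_m=\lc(\omega_2)$ in the first case, and $s_m=\bar\mu^{\epsilon(m)}(\omega_1-nm)/p^r$ in the other two. So $s_m\neq0$ exactly when the level of $J_m^-$ satisfies the linking condition of Definition \ref{D:adm}. No other level satisfies that condition at $m$.

Next we decide when $G_i$ is positive. Let $s=\fl{\log_pi}$. Then $G_i(p^s)=H_{i,1}(p^s)=ep^s(\Delta_i-1)$. If $\Delta_i\geq1$, then $n\geq e(s+1)$, and \eqref{E:digits} shows that $G_i\geq G_i(p^s)$ on $[p^s,p^{s+1})$. Hence $G_i>0$ on $(0,\infty)$ if and only if $\Delta_i>1$, and $G_i\geq0$ if and only if $\Delta_i\geq1$.

If $\Delta_i>1$, the component $(0,\infty)$ of level $0$ occurs in no equation \eqref{E:link}. It contributes only if $0\in\Lambda$, and then it contributes the solutions $c\in k$ of $c=\bar\mu^{-pi}c^p$. Altogether its contribution has dimension $1$ if $d\mid i$, and $0$ otherwise.

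Suppose $p\mid n$. Then \eqref{E:link} says that $\chi$ vanishes on linked excursions. Each admissible point contributes a copy of $k$, and we are done.

Suppose $p\nmid n$. Call the excursion from the right end of a linked excursion its successor. An excursion has at most one predecessor, and it has none unless it starts at a jump of $G_{i-1}$. So the finitely many scaling classes of low excursions form disjoint paths and cycles. By \eqref{E:link}, the value of $\chi$ on a successor is a fixed non-zero multiple of its value on the predecessor. If $J_m^-$ is not a low linked excursion, then $\chi(J_m^+)=0$. Hence a maximal path contributes a copy of $k$ if its first excursion does not start at a jump of $G_{i-1}$ and its last excursion is not linked. Otherwise it contributes nothing. The contributing paths correspond to the admissible points.

It remains to treat cycles. Passing to a successor preserves the valuation of the level, and scaling by $p$ changes a finite valuation. So a cycle has level $0$. It then forces $G_i\geq0$ with a zero on $(0,\infty)$, that is, $\Delta_i=1$.

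Conversely, let $\Delta_i=1$. Then $p-1\mid ei$. A zero $y\in[i/p,i)$ of $G_i$ is a jump of $G_i$, so $y\in\Z$ or $y=i/p$. Also $ny\in\Z$, so $y\in\Z$ in either case. Every excursion of level $0$ is therefore low and linked, and these form one cycle. On this cycle \eqref{E:link} says that $\chi$ is constant. As before, it contributes dimension $1$ exactly when $d\mid i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
The collapse and the case $i\leq0$ were obtained in \S4. For $i\geq1$ the groups $H^1(i)$ and $H^2(i)$ are finite, and $H^0(i)=0$. Hence $\bar H^0(i)=H^1(i)[p]$ and $\bar H^2(i)=H^2(i)/p$, and $\bar H^1(i)$ is an extension of $H^2(i)[p]$ by $H^1(i)/p$. So (1) and the final statement follow from Proposition \ref{P:H0} and Theorem \ref{T:even}.

For (2), the last column is a quotient of the last column $\Fp[\beta]\{\lambda\gamma\}$ for $\OK$, by Lemma \ref{L:Y}. The class $\beta^{c-1}\lambda\gamma$ has weight $cd+1$. So it survives if and only if $\Delta_{cd}\geq1$.

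For (3), put $i=cd$. Then $\beta^c$ is a unit multiple of $\langle0,pei/(p-1)\rangle_i$. It corresponds to a non-zero constant function on $\{G_i>0\}$, so it is non-zero if and only if $\sup h_0>pei/(p-1)$. Maximizing digit by digit gives
\[
\sup h_0=n+\sum_{j<J}(p-1)p^j(n-ej)=p^J(n-eJ)+e(p+\dots+p^J).
\]
Dividing by $pe$ gives the stated bound.
\end{proof}

\section{Comparison with machine computations}\label{S:comp}

We compare two cases with the tables of \cite{AKN2}.

Let $p=2$, $e=2$ and $f=1$. Then $\Delta_1=n/2-1$, $\Delta_2=n/2-2$ and $\Delta_3=(n-5)/2$. So $\KK_2(R)$, $\KK_4(R)$ and $\KK_6(R)$ first become non-zero at $n=4$, $6$ and $7$ respectively, and $\KK_4(R)\cong\Z/4$ for $n=8$. This agrees with the tables for all six ramified quadratic extensions of $\Q_2$.

Now let $R=\Z/8$ and $i=5$. On $[5/2,3)$, $[3,4)$ and $[4,5)$, the function $G_5$ equals $3y-9$, $3y-10$ and $3y-17$ respectively, and $G_4=G_5+1$ there. The candidates are $y_0=8/3$, $10/3$, $11/3$, $13/3$ and $14/3$, with levels $-1$, $0$, $1$, $-4$ and $-3$.
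\begin{itemize}
\item The excursions from $8/3$, $10/3$ and $14/3$ end at $3$, $4$ and $5$. They are low and not linked.
\item The excursion from $11/3$ is low and linked, but its successor is not low.
\item The excursion from $13/3$ is not low.
\end{itemize}
Thus $a_5=3$, while $\delta_5=0$ and $t_4=0$. So the $2$-part of $\KK_9(\Z/8)$ has order $2^{10}$ and three cyclic factors. The computed group is $\Z/2\oplus\Z/4\oplus\Z/128$.

\begin{thebibliography}{99}
\bibitem{AKN} B.~Antieau, A.~Krause, T.~Nikolaus, \emph{On the $K$-theory of $\mathbf Z/p^n$}, arXiv:2405.04329.
\bibitem{AKN2} B.~Antieau, A.~Krause, T.~Nikolaus, \emph{On the $K$-theory of $\mathbf Z/p^n$ -- announcement}, arXiv:2204.03420.
\bibitem{BMS} B.~Bhatt, M.~Morrow, P.~Scholze, \emph{Topological Hochschild homology and integral $p$-adic Hodge theory}, Publ. Math. IH\'ES 129 (2019).
\bibitem{DS} R.~K.~Dennis, M.~R.~Stein, \emph{$K_2$ of discrete valuation rings}, Adv. Math. 18 (1975).
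\bibitem{DL} H.~Du, T.~Liu, \emph{A prismatic approach to $(\varphi,\hat G)$-modules and $F$-crystals}, arXiv:2107.12240.
\bibitem{HLS} J.~Hahn, I.~Levy, A.~Senger, \emph{Crystallinity for syntomic cohomology, \'etale cohomology, and algebraic $K$-theory}, arXiv:2409.20543.
\bibitem{Herr} L.~Herr, \emph{Une approche nouvelle de la dualit\'e locale de Tate}, Math. Ann. 320 (2001).
\bibitem{HM1} L.~Hesselholt, I.~Madsen, \emph{Cyclic polytopes and $K$-theory of truncated polynomial algebras}, Invent. Math. 130 (1997).
\bibitem{HM2} L.~Hesselholt, I.~Madsen, \emph{On the $K$-theory of local fields}, Ann. of Math. 158 (2003).
\bibitem{KS} A.~Krause, A.~Senger, \emph{Exact bounds for even vanishing of $K_*(\Z/p^n)$}, arXiv:2409.20523.
\bibitem{LW} R.~Liu, G.~Wang, \emph{Topological cyclic homology of local fields}, Invent. Math. 230 (2022); arXiv:2012.15014.
\bibitem{Wei} C.~Weibel, \emph{The $K$-book}, Graduate Studies in Mathematics 145, Amer. Math. Soc., 2013.
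\end{thebibliography}

\end{document}
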